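\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ub}{\mathscr{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\newcommand{\step}[2]{\par\smallskip\noindent Step #1: \emph{#2.}}

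\begin{document}
\title{The Exact Order of the Diffusive Expansion of Transport Equation in Smooth Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady one-speed neutron transport equation with in-flow data and Knudsen number $\e$ in an arbitrary smooth bounded domain of $\R^d$. In a planar annulus, Wu, Yang and Guo approximated the solution within $O(\e)$ in $L^\infty$ by an interior solution and boundary layers which depend on $\e$. We obtain such an approximation to every order, in every smooth domain and for bounded data. We then determine how far the interior solution can be expanded with coefficients independent of $\e$. For smooth data, an expansion in powers and logarithms always holds with error $O(\e^{7-\theta})$ for every $\theta>0$. It has at most one fractional term, of order $\e^{13/2}$, which we compute and which does occur when $d\geq3$. A counterexample shows that the exponent $7$ is optimal in every dimension.
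\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Notation}

\subsection{Problem Formulation}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded connected open set with $C^\infty$ boundary $\Sigma$ and inward unit normal $\nu$. No convexity is assumed. We study the equation
\begin{equation}\label{transport}
\left\{\begin{array}{rcll}
\e w\cdot\nabla_xu^\e+u^\e-\bar u^\e&=&0&\text{in }\Omega\times\Sp^{d-1},\\
u^\e(s,w)&=&g(s,w)&\text{for }s\in\Sigma\text{ and }w\cdot\nu(s)>0,
\end{array}\right.
\end{equation}
where $\bar u^\e$ is the average of $u^\e$ over $w\in\Sp^{d-1}$ and $g$ is a bounded Borel function on $\Sigma\times\Sp^{d-1}$. A solution is a bounded function with $u^\e=\mathcal T[\bar u^\e]$, where
\begin{equation}\label{ray}
\mathcal T[\rho](x,w)=e^{-r_b}g(x-\e r_bw,w)+\int_0^{r_b}e^{-r}\rho(x-\e rw)\ud r,\qquad r_b=\inf\{r>0:\ x-\e rw\notin\Omega\}.
\end{equation}

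When $\Omega$ is a planar annulus and $g\in C^3$, the main theorem of Wu, Yang and Guo \cite{WYG} states that
\begin{equation}\label{old}
\nm{u^\e-U_0^\e-\ub^\e_{+,0}-\ub^\e_{-,0}}_{L^\infty}=O(\e).
\end{equation}
Here $U_0^\e$ is harmonic, the layers $\ub^\e_{\pm,0}$ solve Milne problems with geometric correction, and all three depend on $\e$. The theorem also shows that the classical $\e$-independent terms cannot be used in \eqref{old}. We answer two questions which this raises. Is there a uniform approximation of arbitrary order in a general domain? Away from the boundary, to what order does $u^\e$ have an expansion whose coefficients do not depend on $\e$?

\subsection{Background and Idea}

The classical theory \cite{LK,BLP,BSS} expands $u^\e$ in integer powers of $\e$. Wu and Guo \cite{WG} found that its boundary layer is wrong in $L^\infty$ in a disk, and introduced the geometric correction. This was carried to the annulus in \cite{WYG} and to smooth convex domains in \cite{GW1,W1,W2}. In a disk or annulus the construction can be continued to higher order by rotation invariance, with terms which depend on $\e$. Li, Lu and Sun \cite{LLS} proved that in a disk the corrected and the classical interior solutions differ by $O(\e^{2/3})$. For non-convex domains, Guo and Wu \cite{GW2} proved the leading-order limit in $L^2$ with rate $\e^{1/2}$. Ouyang and Wu \cite{OW} recently obtained an $L^\infty$ limit in convex polygons. As in their work, we use barriers for the positive integral equation satisfied by $\bar u^\e$.

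The difficulty in a non-convex domain is that the boundary casts shadows. It is known from formal asymptotics that a concave wall carries a sublayer of thickness $\e^2$; see Sone \cite{S} and Sone and Takata \cite{ST}. Davison \cite{D} gave formal expansions outside a large absorbing sphere or cylinder, in which logarithms already appear. These descriptions degenerate in the directions where the normal curvature $\ka$ vanishes. For a smooth boundary this zero set can be very irregular.

Our idea is to write $\e=\la t$ and to study the dependence on $t$ for fixed $\la$. If, for each $\la$, the solution is close to some combination of the functions $t^k\ln^jt$, then a telescoping argument in the manner of Campanato \cite{C} produces a single expansion in $\e$. We are thus free to use cut-offs which depend on $\la$. Such a cut-off removes a thin neighborhood of $\{\ka=0\}$, and the remaining problem can be expanded to all orders. By duality, the removed part reduces to integrals along geodesics of $\Sigma$, which we estimate directly.

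The exponent $7$ has a simple origin. Directions with $\ka>0$ change the effective boundary value by about $\e^2\ka^2$. On a concave strip of width $\e$ between two convex regions, $\ka$ is at most of order $\e^2$. Such a strip contributes $\e^2\cdot\e^4\cdot\e$, and a smooth boundary can contain strips of infinitely many widths.

\subsection{Main Results}

Write $\eta=\operatorname{dist}(x,\Sigma)/\e$. Our first result extends \eqref{old} to every order, domain and dimension. The part of the geometric correction is played by the explicit integral \eqref{ray}.

\begin{theorem}\label{main 1}
Let $g$ be bounded and $\e$ small. There are harmonic functions $U^\e_k(x)$ and boundary layers $\ub_k^\e(x)$ with
$|U_k^\e|+e^{b_k\eta}|\ub^\e_k|\leq C_k\e^{k/3}\sup|g|$, such that $\rho_N=\sum_{k<N}(U_k^\e+\ub_k^\e)$ satisfies, for every $N$,
\begin{equation}
\nm{\bar u^\e-\rho_N}_{L^\infty(\Omega)}+\nm{u^\e-\mathcal T[\rho_N]}_{L^\infty(\Omega\times\Sp^{d-1})}\leq C_N\e^{N/3}\sup|g|.
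\end{equation}
The constants $b_k,C_k>0$ depend only on $k$ and $\Omega$. Each pair $(U_k^\e,\ub_k^\e)$ is obtained from the preceding ones by solving flat half-space problems and one Dirichlet problem for the Laplace equation.
\end{theorem}

The second result needs some geometry. Let $S\Sigma$ be the unit tangent bundle of $\Sigma$, with points $\xi=(s,\om)$, geodesic flow $\xi_v=(s_v,\om_v)$ and invariant measure $\mathrm d\xi=\mathrm ds\ud\om$. When $d=2$, $\mathrm d\om$ is the counting measure. The normal curvature $\ka(\xi)$ is defined by $\ddot s_v=-\ka(\xi_v)\nu(s_v)$, so it is positive on the inner circle of an annulus. A dot denotes differentiation along the flow, and $a_\pm=\max(\pm a,0)$. The hypersurface $\N=\{\ka=0,\ \dot\ka\neq0\}$ is transversal to the flow, and carries the measure $\varpi$ defined by $\mathrm d\xi=\mathrm d\varpi\ud v$.

Let $\phi_0(s,\eta)$ be the velocity average of the bounded solution of the flat Milne problem
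$(w\cdot\nu)\p_\eta f+f-\bar f=0$ with in-flow data $g(s,\cdot)$. Put $D(s,\om)=\phi_0(s,0)-g(s,\om)$, and let $P(x,s)$ be the Poisson kernel of $\Omega$.

\begin{theorem}\label{main 2}
Let $g\in C^\infty(\Sigma\times\Sp^{d-1})$. There are finitely many harmonic functions $U_{k,j}$, independent of $\e$, such that for every $\theta>0$, uniformly on compact subsets of $\Omega$,
\begin{equation}\label{expansion}
\bar u^\e=\sum_{k=0}^6\sum_{j\geq0}\e^k(\ln\e)^jU_{k,j}+\e^{13/2}U_*+O(\e^{7-\theta}).
\end{equation}
Here, for a constant $c_d>0$ which depends only on $d$,
\begin{equation}\label{Ustar}
U_*(x)=c_d\int_\N P(x,s)\,\dot\ka_+^{5/2}\int_{S_s\Sigma}\big(D(s,\om)+D(s,\om')\big)\sqrt{\ka_+(s,\om')}\ud\om'\ud\varpi(s,\om).
\end{equation}
\end{theorem}

\begin{theorem}\label{main 3}
For each $d\geq2$ there is a smooth bounded domain $\Omega\subset\R^d$ with the following property. For any $x_0\in\Omega$ and all $g$ outside a meagre subset of $C^\infty(\Sigma\times\Sp^{d-1})$, there is no $\theta>0$ for which $\bar u^\e(x_0)$ equals a finite linear combination of terms $\e^a(\ln\e)^j$, with $a\in\R$ and $j\in\mathbb N_0$, up to an error $O(\e^{7+\theta})$.
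\end{theorem}

\begin{remark}
If $d=2$ then $U_*=0$, because $\ka(s,\om')=\ka(s,\om)$. If $d\geq3$ and $g=w\cdot\nu$, then $D$ is a positive constant. In this case $U_*>0$ as soon as $\N$ has a point over a saddle point of $\Sigma$, for instance when $\Sigma$ contains a neighborhood of the origin in $\{x_d=x_1x_2+x_1^3\}$. We do not decide whether terms of order $\e^7(\ln\e)^j$ can be added to \eqref{expansion} so that the error becomes $O(\e^7)$.
\end{remark}

\subsection{Notation and Structure}

We write $\e=\la t$, where $\la\to0$, and all estimates are locally uniform in $t\in(0,\infty)$. We write $A\preceq B$ or $A=\Ot(B)$ if $|A|\leq C_\theta\la^{-\theta}B$ for every $\theta>0$. A quantity is \emph{negligible} if it is $O(\la^N)$ for every $N$. Smooth data $g$ may depend on $\la$, but not on $t$, provided $\nm{g}_{C^n}\preceq1$ for all $n$. This freedom is used only for Theorem \ref{main 3}.

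Section 2 expands the integral equation near the boundary. Section 3 solves the Milne problem and follows the dependence of its solution on $t$. Section 4 contains the remainder estimates, including those near $\{\ka=0\}$. The three theorems are proved in Section 5.

\section{Asymptotic Analysis}

\subsection{Integral Formulation}

Put $c_0=1/|\Sp^{d-1}|$, $k(x)=c_0|x|^{1-d}e^{-|x|}$ and $k_\e=\e^{-d}k(\cdot/\e)$. Then $k_\e$ is a radial probability density with mass $e^{-r}$ outside the ball of radius $\e r$. A pair $x,y\in\Omega$ is \emph{hidden} if the segment $[x,y]$ is not contained in $\Omega$. A pair is \emph{short} if $|x-y|\leq l_0:=\la|\ln\la|^2$. Pairs at distance $l_0/2$ or more contribute negligibly to the integrals below. With $w=(x-y)/|x-y|$, define for $x\in\Omega$
\begin{gather*}
K\phi(x)=\int_\Omega k_\e(x-y)\phi(y)\ud y,\qquad E[\Phi](x)=\int_{\R^d\setminus\Omega}k_\e(x-y)\Phi(y,w)\ud y,\\
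V[\Phi](x)=\int_{\{y:\ x,y\text{ hidden}\}}k_\e(x-y)\Phi(y,w)\ud y.
\end{gather*}
We write $V\phi$ when $\phi$ does not depend on $w$. Averaging \eqref{ray} shows that $\rho=\bar u^\e$ solves
\begin{equation}\label{Peierls}
(1-K+V)\rho=S,\qquad S=c_0\int_{\Sp^{d-1}} e^{-r_b}g(x-\e r_bw,w)\ud w,\qquad|S|\leq e^{-\eta}\sup|g|.
\end{equation}
The kernels of $K$ and $V$ are symmetric, $0\leq V\leq K$, and $K$ has norm less than one on bounded functions. Hence $\G_0=(1-K)^{-1}$ and $\G=(1-K+V)^{-1}$ are given by Neumann series, and $0\leq\G\leq\G_0$. In particular \eqref{transport} has a unique solution.

If $g$ is smooth, extend it smoothly with compact support in $x$ and put $\tilde g=g+\e w\cdot\nabla_xg$. Since
$e^{-r_b}g(x-\e r_bw,w)=\int_{r_b}^\infty e^{-r}\tilde g(x-\e rw,w)\ud r$, we have $S=E[\tilde g]+V[\tilde g]$. Therefore
\begin{equation}\label{split}
\rho=\rho^*-\G V[\rho^*-\tilde g],\qquad \rho^*:=\G_0E[\tilde g].
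\end{equation}

\subsection{Geometry of the Shadow}

\noindent{\it Substitution 1}: Near $\Sigma$ write $x=s+z\nu(s)$, so that $z=\e\eta$ is the signed distance. Let $\psi(z)$ be a fixed cut-off, equal to one near $0$ and supported where these coordinates are valid.

\smallskip\noindent{\it Substitution 2}: Near $s$, the boundary is a graph $\{s+\tau-\gamma_s(\tau)\nu(s):\ \tau\in T_s\Sigma\}$. We write a second point $y=s'+z'\nu(s')$ as
\begin{equation}\label{graph}
y=s+l\om+\big(\hat z-\gamma_s(l\om)\big)\nu(s),\qquad\xi=(s,\om)\in S\Sigma,\quad l\geq0.
\end{equation}
Then $\mathrm dy=l^{d-2}\ud l\ud\om\ud\hat z$ and $\hat z=z'J(s,l\om,z')$, where $J=1+O(l^2)$ is smooth. Put $\mathsf k(\xi,v)=\p_v^2\gamma_s(v\om)$.

For a continuous function $c$ on $[0,l]$, let $\Hd[c]$ be the set of $(z,\hat z)\in(0,\infty)^2$ for which the solution of
\[
Z''=c,\qquad Z(0)=z,\qquad Z(l)=\hat z
\]
has a zero in $[0,l]$. For $c=\mathsf k(\xi,\cdot)$, the function $Z$ is the height of $[x,y]$ above the graph. So a short pair is hidden exactly when $(z,\hat z)\in\Hd[\mathsf k(\xi,\cdot)]$.

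\begin{lemma}\label{geometry}
(i) The set $\Hd[c]$ is empty if $c\leq0$, and it lies in $[0,l^2\nm c_\infty]^2$. The symmetric difference of $\Hd[c]$ and $\Hd[\tilde c]$ has area at most $Cl^4(\nm c_\infty+\nm{\tilde c}_\infty)\nm{c-\tilde c}_\infty$.

(ii) If $c$ is positive or strictly increasing, then
\begin{equation}\label{envelope}
\begin{gathered}
\Hd[c]=\big\{(z(p),\hat z):\ 0<p<l,\ z(p)>0,\ 0<\hat z\leq\hat z(p)\big\},\\
z(p)=\int_0^pv\,c(v)\ud v,\qquad\hat z(p)=\int_p^l(l-v)c(v)\ud v,
\end{gathered}
\end{equation}
and $z(p)$ is strictly increasing where it is positive.

(iii) Let $l$ be small and $\ka_*=\max_{0\leq v\leq l}|\ka(\xi_v)|$. Then $\mathsf k(\xi,v)=\ka(\xi_v)+O(\ka_*l^2)$ on $[0,l]$. A short hidden pair satisfies
\[
z+z'+|y-s_l|\leq C\ka_*l^2,\qquad|w+\om_l|\leq C\ka_*l,\qquad|x-y|=l(1+O(l^2)).
\]
\end{lemma}
\begin{proof}
(i) If $Z$ has a zero, it has a nonpositive interior minimum. This is impossible for concave $Z$, and Taylor's formula at the minimum bounds $z$ and $\hat z$. Replacing $c$ by $\tilde c$ changes $Z$ by at most $l^2\nm{c-\tilde c}_\infty$, while adding a constant to both $z$ and $\hat z$ adds it to $Z$. So each line parallel to the diagonal meets the symmetric difference in length at most $Cl^2\nm{c-\tilde c}_\infty$.

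(ii) If $z(p)>0$ then $c>0$ on $[p,l]$, so $z(\cdot)$ increases from there on. Lowering $\hat z$ preserves membership in $\Hd[c]$. For the largest $\hat z$ allowed by a given $z$, the function $Z$ has a double zero at some $p\in(0,l)$. A double zero at $p$ is equivalent to $(z,\hat z)=(z(p),\hat z(p))$.

(iii) Write $s_v=s+\tau(v)-\gamma_s(\tau(v))\nu(s)$. The tangential part of the geodesic equation gives $\tau''=O(\ka_*l)$, so $\tau'=\om+O(\ka_*l^2)$ and $\tau=v\om+O(\ka_*l^3)$. The normal part gives $(\gamma_s\circ\tau)''=\ka(\xi_v)(1+O(l^2))$. Since $\nabla\gamma_s(\tau)=O(l)$, the chain rule proves the first claim. The others follow from (i) and \eqref{graph}.
\end{proof}

Thus on short hidden pairs
\begin{equation}\label{measure}
k_\e(x-y)\ud y=c_0\big(1+\Ot(\la^2)\big)e^{-l/\e}\frac{\mathrm dl}{\e l}\ud\om\ud\hat z.
\end{equation}
In particular $V1\preceq\la$, and $V1$ is negligible for $\eta\geq\la|\ln\la|^5$.

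We now separate the directions in which $\ka$ is positive and varies slowly. Fix $0<\delta<1/20$ and a smooth $\Theta:\R\to[0,1]$ with $\Theta=0$ on $(-\infty,1]$ and $\Theta=1$ on $[2,\infty)$. On $S\Sigma$ put
\begin{equation}\label{cutoff}
L=\la^{1-\delta},\qquad\mu=L\sqrt{|\nabla\ka|^2+L^2},\qquad\chi=\Theta(\ka/\mu),\qquad\Z=\{|\ka|\leq2\mu\}.
\end{equation}
Let $V_\chi$ be the operator $V$ with the factor $\psi(z)\chi(\xi)$ inserted, where $\om$ is the direction of the tangential part of $y-x$. Put $\G_\chi=(1-K+V_\chi)^{-1}$, so that $0\leq\G_\chi\leq\G_0$.

\begin{lemma}\label{cut}
We have $|\nabla^n\chi|\leq C_nL^{-n}$ and
\begin{equation}\label{slow}
|\nabla_{\xi,v}^n\mathsf k(\xi,v)|\leq C_nL^{-n}\ka(\xi)\qquad\text{for }\xi\in\operatorname{supp}\chi,\ |v|\leq L,\ n\geq0.
\end{equation}
On $0\leq v\leq l_0$, the three functions $\mathsf k(\xi,v)$, $\ka(\xi_v)$ and $\ka(\xi)+v\dot\ka(\xi)$ are $O(\mu(\xi))$ if $\xi\in\Z$. They are negative if $\xi\notin\Z$ and $\chi(\xi)<1$. Finally,
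\begin{equation}\label{small}
\int_\Z\mu^2\ud\xi\leq CL^3.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{geometry}(iii), $\mathsf k(\xi,0)=\ka$ and $\p_v\mathsf k(\xi,0)=\dot\ka$. Since $\mu\geq\max(L|\nabla\ka|,L^2)$, we get $|\nabla^n\mathsf k|\leq C_nL^{-n}\mu(\xi)$ for $n\geq1$ and $|v|\leq L$. Also $|\nabla^n\mu|\leq C_nL^{-n}\mu$, and $\mu\leq\ka$ on $\operatorname{supp}\chi$. As $l_0/L\to0$, this proves all claims except \eqref{small}. For a smooth function $\varphi$ on the closed manifold $S\Sigma$, integrate $\Delta\varphi$ against the truncation of $\varphi$ at the levels $\pm r$. This gives
\begin{equation}\label{level}
\int_{|\varphi|\leq r}|\nabla\varphi|^2\ud\xi\leq C(\varphi)r.
\end{equation}
Now \eqref{small} follows, because $|\ka|\leq CL$ on $\Z$.
\end{proof}

\subsection{Interior and Milne Expansions}

We allow either the choice \eqref{cutoff}, or the choice $\chi=0$, $\delta=1$, $L=1$. A pair $h(s)$, $f(s,\eta)$, depending on $\la$ and $t$, is \emph{controlled} if for some $b>0$ and all $n$
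\[
\nm h_{C^n(\Sigma)}+\sup_{\eta\geq0}e^{b\eta}\nm{f(\cdot,\eta)}_{C^n(\Sigma)}\preceq L^{-n}.
\]
No derivative in $\eta$ is required. We denote by $H$ the harmonic extension of $h$ to $\Omega$. The Schauder estimates, with arbitrarily small H\"older exponent, give $\nm H_{C^n(\bar\Omega)}\preceq L^{-n}$.

A \emph{Milne kernel} is a function of the form
\begin{equation}\label{kernel}
A(s,r)=\int_0^1e^{-|r|/\varsigma}\Big(\frac{|r|}{\varsigma}\Big)^iY_\pm(s,\varsigma)\frac{\mathrm d\varsigma}{\varsigma}\qquad\text{for }\pm r>0.
\end{equation}
Here $i\geq0$ is an integer, and $Y_\pm$ is smooth for $0\leq\varsigma<1$ and integrable in $\varsigma$ together with its $s$-derivatives. The Mellin transform in $|r|$ is $\Gamma(q+i)\int_0^1\varsigma^{q-1}Y_\pm\ud\varsigma$. It decays rapidly on vertical lines and has poles of order at most two at $q=0,-1,\dots$. Hence, as $r\to0\pm$, the kernel has an asymptotic expansion in $|r|^j$ and $|r|^j\ln|r|$, $j\geq0$, which may be differentiated. Also
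\begin{equation}\label{kernel bound}
|A|\leq C\ln(e+|r|^{-1})e^{-|r|/2},\qquad|\p_r^nA|\leq C_n|r|^{-n}e^{-|r|/2}\quad(n\geq1).
\end{equation}
The same holds for the $s$-derivatives. We write $\A f=\int_0^\infty A(s,\eta'-\eta)f(s,\eta')\ud\eta'$. The basic example is $k_0(r)=\int_{\R^{d-1}}k(\tau,r)\ud\tau$, whose operator we call $K_0$.

\begin{lemma}\label{consistency}
For each $n$ there is a linear operator $\mathcal R_n$ such that, for controlled pairs and uniformly in $\Omega$,
\begin{equation}
(1-K+V_\chi)(H+\psi f)=\psi\big((1-K_0)(h+f)+\mathcal R_n(h,f)\big)+\Ot(\la^{n\delta}).
\end{equation}
The function $\mathcal R_n(h,f)$ is a finite sum of terms of three types:
\begin{align}
&\e^m\eta^p\A\mathcal Df,&&m\geq1,\label{type a}\\
&\e^{m+j}\eta^p\Big(\int_{-\infty}^{-\eta}A(s,r)\ud r\Big)\mathcal D\p_\nu^jH,&&m+j\geq1,\label{type b}\\
&\e^{m+1}\one_{\eta\leq1}\int_0^{1/\e}W(s,\eta/\e,\zeta')\,\mathcal D\tilde f(s,\e\zeta')\ud\zeta',&&\tilde f=f\text{ or }(\e\eta)^j\p_\nu^jH.\label{type c}
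\end{align}
Here $\mathcal D$ is a fixed differential operator on $\Sigma$ of order $i\leq m$. The kernel $W$ does not depend on $t$, vanishes if $\chi=0$, and satisfies
\begin{equation}\label{W}
|\nabla_s^{n'}W(s,\zeta,\zeta')|\preceq L^{i-m-n'}(1+|\ln\zeta'|)e^{-c\sqrt\zeta-c\sqrt{\zeta'}}\qquad(n'\geq0).
\end{equation}
If all derivatives of $G(y,w)$ are $\preceq1$, then $E[G]$ and $V_\chi[G]$ have the same kind of expansion, of types \eqref{type b} and \eqref{type c} respectively, with $j=0$, $m\geq0$, and with $\mathcal D\p_\nu^jH$ and $\mathcal D\tilde f$ replaced by $1$.
\end{lemma}
\begin{proof}
\step{1}{Interior part} Extend $H$ to $\R^d$ by a fixed smooth extension operator. Its Taylor polynomials at points of $\Omega$ are harmonic and $k_\e$ is radial. So $k_\e*H=H+\Ot((\e/L)^n)$ in $\Omega$, that is,
\[
(1-K)H=E[H]+\Ot(\la^{n\delta}).
\]
In all remaining terms we may restrict to short pairs with $z\leq l_0$, where powers of the stretched variables are $\preceq1$. There we replace $H$ by $\sum_{j<n}(\e\eta)^j\p_\nu^jH(s)/j!$.

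\step{2}{The operators $K$ and $E$} In \eqref{graph} put $l\om=\e\tau$, $z'=\e\eta'$ and $r=\eta'-\eta$. Then
\begin{equation}\label{difference}
\e^{-1}(y-x)=\tau+\big(r+\mathsf c(s,\e\tau,\e\eta')\cdot\tau\big)\nu(s),
\end{equation}
where $\mathsf c$ is smooth and $\mathsf c(s,0,\cdot)=0$. Write $(\tau,r)=\varrho\vartheta$ with $|\vartheta|=1$. The quantities $|y-x|/(\e\varrho)$, $w$, $s'$ and $\p\hat z/\p z'$ are smooth functions of $(s,\vartheta,\e\varrho,\e\eta)$. Apply Taylor's formula in $\e$ to $k_\e(x-y)f(s',\eta')\ud y$, keeping the function $f$ fixed. The remainder is $\Ot((\e/L)^n)$, and the terms have the form
\[
\e^m\eta^p\varrho^{i'+1-d}e^{-\varrho}Y(s,\vartheta)\,\mathcal Df(s,\eta')\ud\tau\ud\eta'
\]
with $i'\geq0$ and $Y$ smooth. Since $\varrho^{1-d}\ud\tau\ud r=\mathrm d\varrho\ud\vartheta$, integration in $\tau$ gives \eqref{kernel} with $\varsigma=|r|/\varrho$. The range $\eta'>0$ gives $K_0f$ and \eqref{type a}. The range $\eta'<0$ gives $(1-K_0)h$ and \eqref{type b}.

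\step{3}{The operator $V_\chi$} Let $\xi\in\operatorname{supp}\chi$ and $\ka=\ka(\xi)$. By \eqref{slow}, for $|p|,|v|\leq cL$ we have $\mathsf k\geq\ka/2$ and
\[
\int_p^v(v-v')\mathsf k(\xi,v')\ud v'=\tfrac12\ka(v-p)^2\mathsf e(\xi,p,v)^2,\qquad\mathsf e(\xi,0,0)=1,\quad|\nabla^i\mathsf e|\leq C_iL^{-i}.
\]
Put $u_1=\sqrt{2z/\ka}$ and $u_2=\sqrt{2z'/\ka}$. These are $O(l)$ on hidden pairs. By \eqref{envelope}, the pair is hidden exactly when $(l-p)\mathsf e(\xi,p,l)\geq u_2\sqrt J$, where $p$ solves $p\,\mathsf e(\xi,p,0)=u_1$. Rescale all variables by $L$ and apply the implicit function theorem. The condition becomes $l\geq l_*(\xi,u_1,u_2)$, with
\[
l_*=u_1+u_2+O\big((u_1+u_2)^2/L\big),\qquad|\nabla^il_*|\leq C_iL^{1-i}.
\]
Now put $z=\e^2\zeta$, $z'=\e^2\zeta'$, $T_1=\sqrt{2\zeta/\ka}$, $T_2=\sqrt{2\zeta'/\ka}$ and $T=T_1+T_2$. The threshold for $|\tau|=l/\e$ is
\[
\tau_*=\int_0^1(T_1\p_{u_1}+T_2\p_{u_2})l_*(\xi,a\e T_1,a\e T_2)\ud a.
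\]
For fixed $\zeta,\zeta'$ and $0\leq\e\leq cL/T$, it is comparable to $T$ and $|\nabla_\xi^i\p_\e^m\tau_*|\leq CL^{-i-m}T^{m+1}$.

Substitute $|\tau|=a\tau_*$, so that the hidden region is $a\geq1$. By \eqref{difference}, $y-x=l(\om+\mathsf q\nu)$ with $\mathsf q=\e(\zeta'-\zeta)/|\tau|+\mathsf c\cdot\om$, and
\[
k_\e(x-y)\ud y=c_0\e\,\frac{e^{-|\tau|\sqrt{1+\mathsf q^2}}}{(1+\mathsf q^2)^{(d-1)/2}}\frac{\p\hat z}{\p z'}\frac{\mathrm da}a\ud\om\ud\zeta'.
\]
Since $\zeta+\zeta'\leq CT^2$, each derivative in $\xi$ or $\e$ of $|\tau|$, $\mathsf q$, $w$, $y$ or $f(s',\eta')$ costs at most $L^{-1}$ and a power of $1+aT$. Here the function $f$ and its argument $\eta'=\e\zeta'$ are frozen. Taylor's formula in $\e$ and integration in $a$ and $\om$ give \eqref{type c}, with remainder $\Ot((\e/L)^n)$. The bound \eqref{W} follows by estimating $\int_1^\infty e^{-aT/2}\ud a/a$, since $T\geq c(\sqrt\zeta+\sqrt{\zeta'})$.

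A factor $G(y,w)$ is treated in Steps 2 and 3 as part of the kernel.
\end{proof}

\section{Milne Problem with Two Scales}

\subsection{$L^\infty$ Estimate and Exponential Decay}

We begin with the classical decomposition of the point-source solution \cite{CHP}.

\begin{lemma}\label{source}
There is a finite measure $k^\sharp$ on $\R^d$ with Fourier transform $(1-\hat k(q))^{-1}-d|q|^{-2}$. For some $b_0\in(0,1/4]$, it has a density $O(e^{-2b_0|x|})$ on $|x|\geq1$.
\end{lemma}
\begin{proof}
The function $\hat k(q)=c_0\int(1+(w\cdot q)^2)^{-1}\ud w$ is holomorphic and $O((1+|q|)^{-1})$ for $|\operatorname{Im}q|\leq1/2$. It is less than one for real $q\neq0$. Near $0$ it is an analytic function of $q^2=q\cdot q$, equal to $1-q^2/d+\cdots$. With $n=d+1$, write
\[
\frac1{1-\hat k}-\frac d{q^2}=\sum_{i<n}\hat k^i-\sum_{i=1}^n\frac d{(1+q^2)^i}+\Big(\frac{\hat k^n}{1-\hat k}-\frac d{q^2(1+q^2)^n}\Big).
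\]
The sums are transforms of convolution powers of $k$ and of Bessel kernels. The last term is holomorphic and $O((1+|q|)^{-n})$ in a strip about $\R^d$, so its inverse transform decays exponentially.
\end{proof}

Let $\mathbb K\phi=k*(\one_{\eta>0}\phi)$ act on functions of $(\tau,\eta)\in\R^{d-1}\times[0,\infty)$. The flat half-space problem is $(1-\mathbb K)\phi=F$.

\begin{theorem}\label{half space}
Let $0<b\leq b_0$ and $|F|\leq e^{-b\eta}$. Then $\phi=\sum_{i\geq0}\mathbb K^iF$ converges, and $\phi=H^\flat+f$, where $H^\flat$ is harmonic in $\{\eta>-1\}$, $|H^\flat|\leq C$ there, and $|f|\leq Ce^{-b'\eta}$. The decomposition is linear in $F$, and $C,b'>0$ depend only on $b$ and $d$.
\end{theorem}
\begin{proof}
\step{1}{Barrier} We have $k*e^{-b\eta}=c_0\int(1-b^2w_d^2)^{-1}\ud w\;e^{-b\eta}=(1+3c)e^{-b\eta}$ with $c>0$. The part of this convolution coming from the lower half-space is at most $\int_\eta^\infty e^{-r}e^{b(r-\eta)}\ud r\leq2e^{-\eta}$. Hence, for some $R$,
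\begin{equation}\label{barrier}
(1-\mathbb K)(-e^{-b\eta})\geq2ce^{-b\eta}-2e^{-\eta}\geq ce^{-b\eta}-2\cdot\one_{\eta\leq R}.
\end{equation}
The function $(1-\mathbb K)1$ is positive, and bounded below on $\eta\leq R$. So for large $C$, the function $B=C-e^{-b\eta}/c$ is nonnegative and $(1-\mathbb K)B\geq e^{-b\eta}$. Thus $\sum\mathbb K^i|F|\leq B$.

\step{2}{Decomposition} Extend $\phi$ by zero. Then $\tilde F=\phi-k*\phi=O(e^{-b|\eta|})$ on $\R^d$. By Lemma \ref{source}, $k^\sharp*\tilde F=O(e^{-b|\eta|})$, and the bounded function $v=\phi-k^\sharp*\tilde F$ solves $-\Delta v=d\tilde F$. Let $\vartheta(q)$ be a cut-off on $\R^{d-1}$, equal to one near $0$ and supported in $|q|\leq b/2$. Then
\[
\mathsf g(q,r)=(1-\vartheta(q))\frac{e^{-|q||r|}}{2|q|}+\vartheta(q)\one_{r<0}\frac{\sinh(|q|r)}{|q|}
\]
is a fundamental solution of $|q|^2-\p_r^2$. A dyadic decomposition in $q$ shows that its inverse transform has $L^1_\tau$ norm at most $Ce^{-c'|r|}+C\one_{r<0}e^{3b|r|/4}$. So $v_1=d\int\mathsf g(-\mathrm i\nabla_\tau,\eta-\eta')\tilde F(\cdot,\eta')\ud\eta'$ solves $-\Delta v_1=d\tilde F$ and is $O(e^{-b'\eta})$ for $\eta>-1$. Take $H^\flat=v-v_1$ and $f=v_1+k^\sharp*\tilde F$.
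\end{proof}

If $F$ does not depend on $\tau$, then $\mathbb K=K_0$ and $H^\flat$ is a constant $h$. We then write $\mathcal MF=(h,f)$, so that $(1-K_0)(h+f)=F$. The operator $\mathcal M$ commutes with derivatives in the parameter $s$.

\subsection{Dependence on the Knudsen Number}

Let $\Pm_M$ be the span of the functions $t^k\ln^jt$ with integers $|k|\leq M$ and $0\leq j\leq M$. Let $\Pi_M$ be a projection onto $\Pm_M$ given by interpolation at finitely many fixed nodes. A family $F_\la(t)$ with values in a Banach space is \emph{$N$-expandable} if $(1-\Pi_M)F=O(\la^N)$ for some $M$. Equivalently, on each compact interval, $F$ is within $O(\la^N)$ of an element of $\Pm_M$ whose coefficients may depend on $\la$. The family is \emph{expandable} if this holds for every $N$. In the presence of parameters, $M$ and the constants are required to be uniform. Expandability is preserved by bounded linear maps independent of $t$, and by products of families bounded by a power of $\la^{-1}$.

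\begin{lemma}\label{telescope}
Let $I(\e)$ be bounded, and let $I(\la t)$ be $N$-expandable, where $N>0$ is not an integer. Then $I(\e)=\sum_{0\leq k<N}\sum_{j\leq M}c_{k,j}\e^k\ln^j\e+\Ot(\e^N)$, with $c_{k,j}$ independent of $\e$.
\end{lemma}
\begin{proof}
The space $\Pm_M$ is invariant under dilation. So there are $p_n\in\Pm_M$ with $I(\e)=p_n(\e)+O(2^{-nN})$ on $[2^{-n-1},2^{-n+1}]$. Compare $p_n$ and $p_{n+1}$ on $[2^{-n-1},2^{-n}]$ and rescale. The coefficient of $\e^k\ln^j\e$ in $p_{n+1}-p_n$ is $O(n^M2^{-n(N-k)})$. For $k<N$ the coefficients of $p_n$ therefore converge at this rate, and for $k>N$ they obey this bound. Negative powers are absent because $I$ is bounded.
\end{proof}

We now write $f(\eta;t)$ and regard $h$ and $f$ as taking values in $C^n(\Sigma)$. Let $\E$ be the class of controlled pairs such that, for some $b\in(0,b_0]$, every $n$ and every $\theta\in(0,1)$, the function $h$ is expandable and
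\begin{itemize}
\item[(O)] $e^{b\eta}f(\eta;t)$ is expandable, uniformly for $\eta\geq\la^\theta$;
\item[(I)] $f(t\eta;t)$ is expandable, uniformly for $0\leq\eta\leq\la^\theta$.
\end{itemize}
Condition (O) holds $z/\e$ fixed and condition (I) holds $z/\e^2$ fixed. We write $f\in\E$ for $(0,f)\in\E$. We say that $f$ satisfies (I$_\beta$) if, for every $\theta\in(0,1)$, the family in (I) is $\beta\theta$-expandable.

\begin{lemma}\label{closure}
If $\nm{f(\eta;t)}_{C^n}\leq Ce^{-b\eta}$ and $f$ satisfies {\rm(O)} and {\rm(I$_\beta$)} in $C^n$, then $\A f$ satisfies {\rm(I$_{\beta+1/2}$)} in $C^n$. If $f\in\E$, then $\A f\in\E$ with the same $b$.
\end{lemma}
\begin{proof}
\step{1}{Matching} Let $\eta_0=\la^{\theta'}$ and $0<\theta''<\theta'<1$. Put $F(t_1,t_2)=f(\eta_0t_2;t_1t_2)$. For fixed $t_2$, this is expandable in $t_1$ by (O). For fixed $t_1$, it is $\beta\theta''$-expandable in $t_2$ by (I$_\beta$) with $\eta=\eta_0/t_1$. Apply $\Pi_M$ in both variables and take $(t_1,t_2)=(t/y,y)$. We find, locally uniformly in $(y,t)$ and for a larger $M$, that
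\begin{equation}\label{match}
f(\eta_0y;t)\text{ is within }O(\la^{\beta\theta''})\text{ of }\Pm_M\otimes\Pm_M.
\end{equation}
Next, at any point $\eta_1$, we have
\begin{equation}\label{three}
\begin{aligned}
\A f(\eta_1;t)={}&t\int_0^{\eta_0}A(ty-\eta_1)f(ty;t)\ud y+\eta_0\int_t^1A(\eta_0y-\eta_1)f(\eta_0y;t)\ud y\\
&+\int_{\eta_0}^\infty A(y-\eta_1)f(y;t)\ud y.
\end{aligned}
\end{equation}

\step{2}{Inner region} Let $\eta_1=t\eta$ with $\eta\leq\la^\theta$. Choose $\theta''<\theta'<\theta$ with $\beta\theta''+\theta'>(\beta+\frac12)\theta$. In the first integral of \eqref{three}, $A(t(y-\eta))$ is expandable by the expansion of $A$ at $0\pm$. In the second, Taylor's formula in $t\eta$ and the same expansion put the kernel within any power of $\la$ of some $\Pm_M\otimes\Pm_M$, since $\eta/\eta_0\leq\la^{\theta-\theta'}$. Note that $\int_t^1y^k\ln^jy\ud y$ lies in some $\Pm_M$. By (I$_\beta$), \eqref{match} and \eqref{kernel bound}, both integrals are within $O(\la^{\beta\theta''}\eta_0|\ln\eta_0|)$ of some $\Pm_M$. The third integral is expandable, by Taylor's formula in $t\eta$ and (O). This proves the first claim, and hence (I) for $\A f$ when $f\in\E$.

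\step{3}{Outer region} Let $f\in\E$, $\eta_1\geq\la^\theta$ and $\theta'>\theta$. Now $\beta$ is arbitrary. In the first two integrals, replace the kernel by its Taylor polynomial about $-\eta_1$. By \eqref{kernel bound}, the remainder of order $m$ is $O(\la^{m(\theta'-\theta)}e^{-\eta_1/2})$. Then use (I) and \eqref{match}. In the third integral the kernel does not depend on $t$, and (O) applies. The weight $e^{-b\eta}$ is preserved because $b\leq1/4$.
\end{proof}

\begin{theorem}\label{Milne}
If $F\in\E$, then $\mathcal MF\in\E$.
\end{theorem}
\begin{proof}
The pair $(h,f)=\mathcal MF$ is controlled by Theorem \ref{half space}. Fix $n$, and multiply $F$ by a power of $\la$ so that it is bounded in the norm $\nm F_b=\sup_\eta e^{b\eta}\nm{F(\eta)}_{C^n}$.

\step{1}{Condition {\rm(O)}} Fix an integer $N$. By Lemma \ref{closure}, $K_0^iF\in\E$ for every $i$. Choose $M$ so that $F_i=(1-\Pi_M)K_0^iF$ is $O(\la^Ne^{-b\eta})$ on $\eta\geq\la^{1/2}$ for all $i\leq3N$. We have $F_{i+1}=K_0F_i$, and $K_0\one_{\eta\leq\la^{1/2}}\leq C\la^{1/3}e^{-b\eta}$ by \eqref{kernel bound}. Hence
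\[
\nm{F_{i+1}}_b\leq C\la^{1/3}\nm{F_i}_b+C\la^N,
\]
and $\nm{F_{3N}}_b\leq C\la^N$. The identity $(h,f)=\big(0,\sum_{i<3N}K_0^iF\big)+\mathcal MK_0^{3N}F$ now shows that $h$ is expandable and that $f$ satisfies (O).

\step{2}{Condition {\rm(I)}} We have $f=F-h\int_{-\infty}^{-\eta}k_0+K_0f$. The first two terms satisfy (I). Being bounded, $f$ satisfies (I$_0$). By Lemma \ref{closure} and induction, it satisfies (I$_\beta$) for every $\beta$.
\end{proof}

\section{Remainder Estimate}

\subsection{$L^\infty$ Estimate}

\begin{theorem}\label{stability}
For $0<b\leq1/2$ and small $\e$, we have $\G_0(\e^2+e^{-b\eta})\leq C(b)$. Moreover $\G_0KV1\preceq\la^2$.
\end{theorem}
\begin{proof}
Let $\eta$ denote the signed distance divided by $\e$ on all of $\R^d$. The distance is $1$-Lipschitz, and smooth near $\Sigma$. By dominated convergence, $e^{b\eta}k_\e*e^{-b\eta}$ tends to its flat value $1+3c$ uniformly near $\Sigma$. So \eqref{barrier} holds there with $K$ in place of $\mathbb K$. Elsewhere it holds up to a negligible error. Next, $(1-K)1=E[1]$ is nonnegative, and is bounded below on $\eta\leq R$ by the exterior ball condition. Finally, if $\Psi=C-|x|^2$ is positive near $\bar\Omega$, then $(1-K)\Psi=2\e^2+E[\Psi]\geq\frac32\e^2$. Thus for large $C'$, the function $B=\Psi+C'-e^{-b\eta}/c$ satisfies $(1-K)B\geq\e^2+e^{-b\eta}$. This gives the first claim.

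For the second claim, use the bounds on $V1$ stated after \eqref{measure}. On short pairs near $\Sigma$, the kernel of $K$ is at most twice the flat one. So \eqref{kernel bound} gives $KV1\preceq\la^2e^{-\eta/2}$ up to a negligible error.
\end{proof}

\begin{theorem}\label{regular}
For $F\in\E$ and every $N$, there is $(h,f)\in\E$ with $\G_\chi(\psi F)=H+\psi f+O(\la^N)$ in $\Omega$. In particular $\G_\chi(\psi F)$ is expandable on compact subsets of $\Omega$.
\end{theorem}
\begin{proof}
We claim that $\la^{-\delta}\mathcal R_n$ maps $\E$ to $\E$. The size estimate holds because $\e/L\leq C\la^\delta$. Terms \eqref{type a} satisfy (O) and (I) by Lemma \ref{closure}, and terms \eqref{type b} by the expansion of $A$ at $0-$. A term \eqref{type c} is negligible for $\eta\geq\la^\theta$, which gives (O). For (I), only $\zeta'\leq\la^{-1/2}$ matters. There $W(s,t\eta/\e,\zeta')=W(s,\eta/\la,\zeta')$ does not depend on $t$, and $\tilde f(t\la\zeta';t)$ is expandable. This proves the claim.

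By Theorem \ref{Milne}, the pair $(h,f)=\mathcal M\sum_{i<n}(-\mathcal R_n\mathcal M)^iF$ lies in $\E$. By Lemma \ref{consistency}, $H+\psi f$ solves the equation up to $\Ot(\la^{n\delta})$. By Theorem \ref{stability} the error in the solution is $\Ot(\la^{n\delta-2})$. Take $n$ large.
\end{proof}

Call a function \emph{admissible} if it is a finite sum
\[
\Phi(y,w)=\one_{\eta\leq1}\sum_{i\geq0}\e^i\big(\phi_i(s,\eta)+G_i(y,w)\big),\qquad y=s+\e\eta\nu(s),
\]
with the following properties. The functions $\phi_i$ and $G_i$ do not depend on $t$, all derivatives of $G_i$ are $\preceq1$, we have $\one_{\eta\leq1}\phi_i\in\E$ with $L=1$, and $|\phi_i(s,\eta)-\phi_i(s,0)|\preceq\eta\ln(e/\eta)$. We write
\[
\Phi_i(\xi)=\phi_i(s,0)+G_i(s,-\om).
\]

Apply the construction of Theorem \ref{regular} with $\chi=0$ to the expansion of $E[\tilde g]$. Only types \eqref{type a} and \eqref{type b} occur, so $(h,f)$ is a polynomial in $\e$ with coefficients in $\E$ independent of $t$. These have the required modulus of continuity, since $\int|A(r+\eta)-A(r)|\ud r\leq C\eta\ln(e/\eta)$ and each Milne solution satisfies $\phi=F+K_0\phi$. The leading source is $c_0\int_{w\cdot\nu>0}e^{-\eta/(w\cdot\nu)}g\ud w$, so the leading profile is the function $\phi_0$ of Section 1. Expanding $H$ in $z$, we conclude:
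\begin{equation}\label{rho star}
\begin{gathered}
\rho^*\text{ is expandable on compact subsets of }\Omega;\\
\text{on }\eta\leq1,\quad\rho^*-\tilde g=\Phi+O(\la^{20})\text{ with }\Phi\text{ admissible and }\Phi_0(s,\om)=D(s,-\om).
\end{gathered}
\end{equation}

\subsection{Interior Estimate}

From now on $x_0$ lies in a compact subset of $\Omega$, and estimates are uniform in $x_0$. Put $\langle f_1,f_2\rangle=\e^{-1}\int_\Omega f_1f_2\ud x$.

\begin{lemma}\label{adjoint}
There is an admissible $\sigma$, independent of $w$, whose leading value is $\sigma_0(s)=c_d'P(x_0,s)$ with $c_d'>0$, and which has the following property. If $F\preceq1$ and $F$ is negligible on $\eta>1$, then
\[
\G F(x_0)=\langle\tilde\sigma,F\rangle+O(\la^{10}),\qquad\tilde\sigma:=\sigma-\G V\sigma=\sigma-V\sigma+\Ot(\la^2).
\]
\end{lemma}
\begin{proof}
Let $\mathsf G$ be the Dirichlet Green function with pole $x_0$, with its harmonic part extended smoothly beyond $\Sigma$. Let $k^\sharp_\e$ be $k^\sharp$ rescaled like $k_\e$, and put $\Xi=d\e^{-2}\mathsf G+k^\sharp_\e(\cdot-x_0)$. By Lemma \ref{source} and Step 1 of Lemma \ref{consistency}, $\Xi-k_\e*\Xi$ equals the Dirac mass at $x_0$ plus a function which is negligible in $\Omega$. Integrate this against $\G_0F$ over $\Omega$ and use the symmetry of $K$. Up to a negligible error,
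\[
\G_0F(x_0)=\int_\Omega\big(\Xi-\G_0E[\Xi]\big)F=\big\langle d\e^{-1}(\mathsf G-\G_0E[\mathsf G])\one_{\eta\leq1},F\big\rangle.
\]
Near $\Sigma$ we have $\mathsf G=\e\eta P(x_0,s)+O(\e^2\eta^2)$. As in \eqref{rho star}, the weight on the right is within $O(\la^{20})$ of an admissible $\sigma$. Its leading profile is $dP(x_0,s)\big(\eta+\sum_iK_0^iF_0\big)$, where $F_0(\eta)=\int_{-\infty}^0k_0(\eta'-\eta)|\eta'|\ud\eta'>0$. This gives $\sigma_0$.

Now use $\G F=\G_0(F-V\G F)$ and the symmetry of $V$ and $\G$. Finally, $|\G V\sigma-V\sigma|\leq\G_0KV|\sigma|\preceq\la^2$.
\end{proof}

The next lemma exhibits a square root at the bottom of the sublayer. It is the source of the power $\e^{13/2}$. For the rest of the paper, $L$ and $\chi$ are given by \eqref{cutoff}.

\begin{lemma}\label{bottom}
If $\Phi$ is admissible and $z\preceq\la^2L$, then $V[\Phi](x)=\e\,\mathsf a_\Phi(s)-\sqrt z\,\mathsf b_\Phi(s)+\Ot(\la L)$, where
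\[
\mathsf a_\Phi=\frac{c_0}2\int\Phi_0\ka_+\ud\om\in C^{0,1}(\Sigma),\qquad\mathsf b_\Phi=c_0\int\Phi_0\sqrt{2\ka_+}\ud\om\in C^{0,1/2}(\Sigma).
\]
\end{lemma}
\begin{proof}
For fixed $z$, $\xi$ and $l$, the hidden values of $\hat z$ fill an interval of length
\[
\sup_{0<v\leq l}\Big(\gamma_s(l\om)+z-\frac lv\big(\gamma_s(v\om)+z\big)\Big)=\big(l\sqrt{\ka_+/2}-\sqrt z\big)_+^2+O(l^3),
\]
since $\gamma_s(v\om)=\ka v^2/2+O(v^3)$. This equals $\frac12\ka_+l^2-l\sqrt{2\ka_+z}+O(l^3+\min(z,l\sqrt z))$. On short hidden pairs, $\Phi=\Phi_0(\xi)+\Ot(\la)$. Integrate with \eqref{measure}.
\end{proof}

\subsection{Estimates near the Zeros of Curvature}

In the next two lemmas $0<l\leq l_0$, and $\mathsf p$ denotes a polynomial whose degree is independent of $\la$ and whose coefficients are bounded by a power of $\la^{-1}$. The weights $\alpha$, $\beta$ and the polynomial do not depend on $t$.

\begin{lemma}\label{area}
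If $\nm\alpha_{C^n}+\nm\beta_{C^n}\preceq L^{-n}$ for all $n$, then
\[
\int_{S\Sigma}\alpha(\xi)\beta(\xi_l)\,\big|\Hd[v\mapsto\ka(\xi_v)]\big|\ud\xi=l^4\big(\mathsf p(l)+\Ot(L^5)\big).
\]
\end{lemma}
\begin{proof}
By invariance of $\mathrm d\xi$, we may replace the integrand at $\xi$ by its average over the points $\xi_{La}$, taken against a fixed smooth probability density supported in $|a|\leq1/40$. For a large constant $B$, call $\xi$ bad if
\[
|\ka|+L|\dot\ka|\leq B(L^2|\ddot\ka|+L^3),
\]
and good otherwise.

\step{1}{Bad points} Here $|\dot\ka|\leq CL$, and $|\ka(\xi_v)|\leq C(L^2|\ddot\ka|+L^3)$ for $|v|\leq L$. By Lemma \ref{geometry}(i), and \eqref{level} with $\varphi=\dot\ka$, these points contribute
\[
\preceq l^4\int_{|\dot\ka|\leq CL}(L^4\ddot\ka^2+L^6)\ud\xi\leq Cl^4L^5.
\]

\step{2}{Good points} Put $\mathsf n=|\ka|+L|\dot\ka|$ and $c(v)=\ka(\xi_{Lv})/\mathsf n$ on $[-1,1]$. Then $|c(0)|+|c'(0)|=1$, each derivative of $c$ is uniformly bounded, and $|c''|\leq1/100$ if $B$ is large. The averaged integrand equals $\mathsf n^2L^4\mathsf M(l/L)$, where
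\[
\mathsf M(r)=\int\mathsf w(a,r)\,\big|\Hd[c(a+\cdot)|_{[0,r]}]\big|\ud a
\]
and all derivatives of $\mathsf w$ are $\preceq1$. We claim that all derivatives of $\mathsf M$ are $\preceq1$ on $[0,1/40]$.

If $|c(0)|\geq1/10$, then $c$ has one sign on $[-1/20,1/20]$. Otherwise $|c'|\geq1/2$ on $[-1,1]$ and $c$ has a zero in $[-1/8,1/8]$. After a reflection, which only changes $\mathsf w$, we may then assume $c'>0$. If $c$ is negative, $\mathsf M=0$. In the two remaining cases, \eqref{envelope} gives
\[
\mathsf M(r)=\int_0^r\int_{a_0(p)}^\infty\mathsf w(a,r)\,p\,c(a+p)\int_p^r(r-v)c(a+v)\ud v\ud a\ud p.
\]
Here $a_0=-\infty$ if $c$ is positive. If $c$ has a zero, $a_0(p)$ is the root of $\int_0^1v\,c(a+pv)\ud v=0$, which has bounded derivatives by the implicit function theorem. This proves the claim.

Since $\mathsf M(r)\preceq r^4$ and $l/L\preceq\la^\delta$, Taylor's formula of high enough order at $r=0$ completes the proof.
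\end{proof}

For the function $c(v)=a+a'v$ on $[0,1]$, put
\[
\m_+(a,a')=\iint_{\Hd[c]}\sqrt{\hat z}\ud z\ud\hat z,\qquad\m_-(a,a')=\iint_{\Hd[c]}\sqrt z\ud z\ud\hat z.
\]

\begin{lemma}\label{half}
We have $\int_\N|\dot\ka|\ud\varpi<\infty$. There is an absolute constant $c_*>0$ such that, if $\nm\alpha_{C^{0,1/2}}\preceq1$, then
\[
\int_{S\Sigma}(1-\chi)\alpha\,\m_\pm(\ka,l\dot\ka)\ud\xi=\mathsf p(l)-c_*l^{7/2}\int_\N\alpha\,\dot\ka_\pm^{5/2}\ud\varpi+\Ot(\la^4).
\]
\end{lemma}
\begin{proof}
\step{1}{The model integrals} The functions $\m_\pm$ are locally bounded, homogeneous of degree $5/2$, and vanish for $a\leq-|a'|$. In \eqref{envelope} we have
\[
z(p)=\tfrac16p^2(3a+2a'p),\qquad\hat z(p)=\tfrac16(1-p)^2\big(3a+a'(1+2p)\big).
\]
So $a^{-5/2}\m_\pm$ is analytic in $a'/a$ for $a>|a'|$. Subtract the first four terms of its series:
\[
\m_\pm(a,a')=\one_{a>0}\sum_{i=0}^3c_i^\pm a^{5/2-i}(a')^i+\mathfrak r_\pm(a,a').
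\]
For $|a'|=1$, the remainder is $O(\min(|a|^{-1/2},|a|^{-3/2}))$. Its integral over $a\in\R$ is the constant term in the expansion of $\int_{-\infty}^R\m_\pm\ud a$ as $R\to\infty$.

Take $a'=1$. Then $\mathrm dz=p(a+p)\ud p$, on the range $3a+2p>0$. Integrate first in $a$. For $\m_-=\int\sqrt z\,\hat z\ud z$, the integrand is $(3a+2p)^{1/2}$ times a polynomial in $a$. Only half-integer powers of $R$ arise, and the constant term is zero. For $\m_+=\int\frac23\hat z^{3/2}\ud z$, put $q=3a+1+2p$, so that $a+p=(q-1+p)/3$. The lower limit $q=1$ gives the constant term
\[
-\frac{2}{27}\,6^{-3/2}\int_0^1p(1-p)^3\Big(\frac27-\frac25(1-p)\Big)\ud p=-\frac2{27}\,6^{-3/2}\Big(\frac1{70}-\frac1{75}\Big)=:-c_*.
\]
Reflection gives $\m_\pm(a,-1)=\m_\mp(a-1,1)$, and the shift does not change the constant term. Therefore
\begin{equation}\label{constants}
\int_\R\mathfrak r_\pm(a,\pm1)\ud a=-c_*,\qquad\int_\R\mathfrak r_\pm(a,\mp1)\ud a=0.
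\end{equation}

\step{2}{Polynomial terms} The four subtracted terms give a polynomial in $l$. Their integrals converge, since $\int|\dot\ka|^3|\ka|^{-1/2}\ud\xi<\infty$ by \eqref{level}. On $\operatorname{supp}\chi$ we have $l|\dot\ka|/\ka\preceq\la^\delta$, so $\int\chi\alpha\,\mathfrak r_\pm(\ka,l\dot\ka)\ud\xi$ is also a polynomial up to $O(\la^4)$. It remains to evaluate $\int\alpha\,\mathfrak r_\pm(\ka,l\dot\ka)\ud\xi$.

\step{3}{The zero set} Let $C_2=1+\nm{\ddot\ka}_\infty$. For $\xi\in\N$, the function $\ka(\xi_v)$ has no zero with $0<|v|\leq|\dot\ka(\xi)|/(2C_2)$. Hence the arcs $\{\xi_v:\ |v|\leq|\dot\ka(\xi)|/(8C_2)\}$, $\xi\in\N$, are embedded and disjoint. Their union has finite measure, which proves the first claim. It contains $\{|\ka|<c\dot\ka^2\}$ for some $c>0$. Outside it, $|\mathfrak r_\pm(\ka,l\dot\ka)|\leq Cl^4\dot\ka^4|\ka|^{-3/2}\leq Cl^4$.

Consider the arc through $\xi\in\N$, and put $\mathsf s=|\dot\ka(\xi)|$. On this arc $a=\ka/|\dot\ka|$ is a coordinate, with $|\mathrm da/\mathrm dv|=1+O(|a|/\mathsf s)$ and end values comparable to $\pm\mathsf s$. The integral over the arc is
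\[
(l\mathsf s)^{5/2}\int\Big(\alpha(\xi)+\Ot\big(|a/\mathsf s|^{1/2}\big)\Big)\mathfrak r_\pm\big(a/l,\operatorname{sgn}\dot\ka\big)\ud a.
\]
The error term contributes $\Ot(\mathsf s^2l^4|\ln l|)$, and extending the main term to $a\in\R$ costs $\Ot(\mathsf s^2l^4)$. Use \eqref{constants} and integrate against $\varpi$.
\end{proof}

\section{Diffusive Limit}

\begin{proof}[\bf Proof of Theorem \ref{main 1}]
Take $\la=\e$ and $\ell=\e^{1/2}$.

\step{1}{One correction} Let $|F|\leq e^{-b\eta}$ in $\Omega$, with $b\leq b_0$. Choose a maximal $\ell$-separated set $\{s_i\}\subset\Sigma$ and a Borel partition of $\Sigma$ into sets $\Sigma_i\subset B(s_i,\ell)$. Choose cut-offs $\psi_i$ on $\Sigma$, equal to one on $B(s_i,\ell)$ and supported in $B(s_i,2\ell)$, with $|\nabla^n\psi_i|\leq C_n\ell^{-n}$. Their supports have bounded overlap.

Near $s_i$ use the coordinates $(\tau,\eta)$, where $\e\tau$ is the projection of $s-s_i$ on $T_{s_i}\Sigma$. Apply Theorem \ref{half space} to $\one_{\Sigma_i}\psi F$ in these coordinates, and let $\phi_i=H_i^\flat+f_i$ be the result. Put
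\[
\hat H=\sum_i\psi_iH_i^\flat,\qquad\ub=\psi\sum_i\psi_if_i,
\]
and let $U$ be harmonic in $\Omega$ with $U=\hat H$ on $\Sigma$. Then $|U|+e^{b'\eta}|\ub|\leq C$, and we may assume $b'\leq b$.

\step{2}{The residual} In the coordinates $(\e\tau,z)$, on $|\e\tau|\leq C\ell$, the Euclidean metric is $I+O(\e+z)$ with bounded derivatives. The $n$-th derivatives of $H_i^\flat$ in these coordinates are $O((\e+z)^{-n})$. Hence $|\Delta\hat H|\leq C/(\ell z)$ for $0<z<\ell$. The function $B=(z/\ell)(1+\ln(\ell/z))$ satisfies $\Delta B\leq-1/(2\ell z)$ there, and equals one at $z=\ell$. By the maximum principle, $|U-\hat H|\leq CB$. Therefore
\[
U+\ub=\sum_i\psi_i\phi_i+\Ot(\e^{1/2})\qquad\text{for }z\leq2l_0.
\]
On short pairs in this region, $\psi_i$ varies by $\Ot(\e^{1/2})$, and the kernel of $K$ equals that of $\mathbb K$ up to a factor $1+\Ot(\e^{1/2})$. Also $V1\preceq\e$. So
\[
F'=F-(1-K+V)(U+\ub)
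\]
is $\Ot(\e^{1/2})$ for $z\leq l_0$. In all of $\Omega$, the mean value property gives $|(1-K)U|\leq Ce^{-\eta}$, and $V1\leq e^{-\eta}$. So $|F'|\leq Ce^{-b'\eta}$. Together, the two bounds give $|F'|\leq C\e^{1/3}e^{-b'\eta/4}$.

\step{3}{Iteration} Start from $F=S$ in \eqref{Peierls}, and repeat the construction with $F'$ in place of $F$. This defines $U_k^\e$ and $\ub_k^\e$, and gives $|(1-K+V)(\rho-\rho_N)|\leq C_N\e^{N/3}e^{-b_N\eta}\sup|g|$. Theorem \ref{stability} bounds $\rho-\rho_N$, and \eqref{ray} gives $|\mathcal T[\rho]-\mathcal T[\rho_N]|\leq\sup|\rho-\rho_N|$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main 2}]
For admissible $\Phi$, let $U_\Phi$ be given by \eqref{Ustar} with $D(s,\om)=\Phi_0(s,-\om)$. We shall prove that
\begin{equation}\label{claim}
\G V[\Phi](x_0)+\e^{13/2}U_\Phi(x_0)\quad\text{is }(7-6\delta)\text{-expandable}.
\end{equation}

\step{1}{Regular directions} Let $\rho_\chi=\G_\chi V_\chi[\Phi]$. By Lemma \ref{consistency}, $V_\chi[\Phi]$ is, up to any power of $\la$, a sum of terms \eqref{type c}. These lie in $\E$, as shown in the proof of Theorem \ref{regular}. So $\rho_\chi(x_0)$ is expandable. By the resolvent identity and Lemma \ref{adjoint},
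\begin{equation}\label{resolvent}
\G V[\Phi](x_0)=\rho_\chi(x_0)+Q+O(\la^{10}),\qquad Q=\big\langle\tilde\sigma,(V-V_\chi)[\Phi-\rho_\chi]\big\rangle.
\end{equation}

\step{2}{The remaining directions} By Lemmas \ref{geometry} and \ref{cut}, a short hidden pair with $\chi(\xi)<1$ satisfies $\xi\in\Z$ and $z,\hat z\leq C\mu l^2\preceq\la^2L$. By \eqref{measure} and \eqref{small},
\begin{equation}\label{mass}
(V-V_\chi)1\preceq\la L,\qquad\langle1,(V-V_\chi)1\rangle\preceq\la^2L^3.
\end{equation}
Theorem \ref{stability} now gives $\rho_\chi=V_\chi[\Phi]+\Ot(\la^2)=V[\Phi]+\Ot(\la L)$. On these pairs, Lemma \ref{geometry}(iii) gives $\Phi(y,w)=(\Phi_0+\e\Phi_1)(\xi_l)+\Ot(\la L)$. Apply Lemma \ref{bottom} to $V\sigma$ at $x$ and to $V[\Phi]$ at $y$. We obtain
\begin{align*}
\tilde\sigma(x)\big(\Phi(y,w)-\rho_\chi(y)\big)={}&\big(\sigma_0+\e(\sigma_1-\mathsf a_\sigma)\big)(s)\,\big(\Phi_0+\e(\Phi_1-\mathsf a_\Phi)\big)(\xi_l)\\
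&+\sqrt z\,\mathsf b_\sigma(s)\Phi_0(\xi)+\sqrt{\hat z}\,\sigma_0(s)\mathsf b_\Phi(s)+\Ot(\la L).
\end{align*}
Here we moved $\mathsf b_\Phi$ from $s'$ to $s$ at the cost $\sqrt{\hat zl}\preceq\la L$. With the same error, we may mollify the Lipschitz functions $\mathsf a_\sigma$ and $\mathsf a_\Phi$ at scale $L$. Denote by $\mathsf I$ the resulting sum of three terms. By \eqref{measure} and \eqref{mass},
\[
Q=\frac{c_0}{\e^2}\int_0^{l_0}e^{-l/\e}\int_{S\Sigma}(1-\chi)\iint_{\Hd[\mathsf k(\xi,\cdot)]}\mathsf I\ud z\ud\hat z\ud\xi\frac{\mathrm dl}l+\Ot(\la^3L^4).
\]

\step{3}{Evaluation of $Q$} In the first term of $\mathsf I$, replace $\mathsf k(\xi,v)$ by $\ka(\xi_v)$. By Lemmas \ref{geometry} and \ref{cut}, this changes the area by $O(\mu^2l^6\one_\Z)$, and changes $Q$ by $\Ot(\la^4L^3)$. By Lemma \ref{area}, this term contributes a polynomial in $t$ of bounded degree, up to $\Ot(\la^2L^5)$.

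In the other two terms, replace $\mathsf k(\xi,v)$ by $\ka+v\dot\ka$. The set changes by area $O(\mu l^6\one_\Z)$, and $\sqrt z,\sqrt{\hat z}\leq C\sqrt\mu\,l$ on both sets. Since $\mu^{3/2}\leq\mu^2/L$, this changes $Q$ by $\Ot(\la^5L^2)$. The integrals of $\sqrt z$ and $\sqrt{\hat z}$ become $l^5\m_-(\ka,l\dot\ka)$ and $l^5\m_+(\ka,l\dot\ka)$. By Lemma \ref{half}, these terms contribute a polynomial in $t$, an error $\Ot(\la^7)$, and
\[
-c_0c_*\Gamma(\tfrac{17}2)\,\e^{13/2}\int_\N\big(\mathsf b_\sigma\Phi_0\,\dot\ka_-^{5/2}+\sigma_0\mathsf b_\Phi\,\dot\ka_+^{5/2}\big)\ud\varpi.
\]
The map $\om\mapsto-\om$ preserves $\ka$ and $\varpi$, and reverses $\dot\ka$. So this expression equals $-\e^{13/2}U_\Phi(x_0)$, with $c_d=\sqrt2c_0^2c_*c_d'\Gamma(17/2)$. All errors are $O(\la^{7-6\delta})$, and \eqref{claim} follows.

\step{4}{Conclusion} By \eqref{split}, \eqref{rho star} and \eqref{claim}, the function $\bar u^\e-\e^{13/2}U_*$ is $(7-6\delta)$-expandable in the supremum norm on any open $\Omega'\Subset\Omega$. Lemma \ref{telescope} gives \eqref{expansion} for $\theta>6\delta$. The coefficients of such an expansion are unique, so they depend neither on $\delta$ nor on $\Omega'$. By Theorem \ref{main 1}, $\bar u^\e$ is negligible modulo the closed subspace of bounded harmonic functions on $\Omega'$. Hence all the coefficients are harmonic.
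\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main 3}]
\step{1}{The domain} Let $\vartheta:\R\to[0,1]$ be smooth, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put $a_j=e^{-j^2}$, $\la_j=e^{-j^3}$ and
\[
\varkappa(s_1)=\sum_{j\geq j_0}a_j\big(\la_j^2-(s_1-2^{-j})^2\big)\vartheta\big(2^{j+3}(s_1-2^{-j})\big).
\]
The terms have disjoint supports, and $\varkappa$ is smooth. For large $j_0$, the plane arc with arclength $|s_1|\leq1$ and curvature $\varkappa$ is a graph. Let $\Omega$ be a smooth bounded domain whose boundary contains the product of this arc with $\{s''\in\R^{d-2}:\ |s''|\leq3\}$. Choose the side so that on this cylinder
\[
\ka(\xi_v)=\om_1^2\varkappa(s_1+v\om_1).
\]
Write $I_g(\e)=\bar u^\e(x_0)$. This is linear in $g$, and $|I_g|\leq\sup|g|$ by \eqref{Peierls} and positivity.

\step{2}{One concave strip} Take $\la=\la_j$ and
\[
g_j(s,w)=\vartheta_j(s)\,w\cdot\nu(s),\qquad\vartheta_j(s)=\vartheta\big(2^{j+5}(s_1-2^{-j})\big)\vartheta(|s''|),
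\]
extended as $\psi(z)g_j(s,w)$. Then $\nm{g_j}_{C^n}\preceq1$ and $a_j^{-1}\preceq1$. The Milne profile $\phi_0$ is $\vartheta_j(s)$ times a fixed positive function of $\eta$.

In \eqref{rho star} write $\Phi=\Phi'+\e\Phi''$, where $\Phi'=\one_{\eta\leq1}(\phi_0-\tilde g_j)$ and $\Phi''$ is admissible. By \eqref{claim}, $\rho^*(x_0)-\e\G V[\Phi''](x_0)$ is within $\Ot(\la^{15/2})$ of $\Pm_M$, with $M$ independent of $j$.

Consider a short hidden pair on which $\Phi'(y,w)\neq0$. Projecting along the generators of the cylinder, we see that the segment passes over a point where $\varkappa>0$. So $|s_1-2^{-j}|\preceq\la$ and $\ka_*\preceq\la^2$. These pairs have total weight $\preceq\la^7$ in $\langle1,V1\rangle$. On them, $\tilde\sigma\Phi'$ equals $\sigma_0\phi_0$, evaluated at $s=(2^{-j},s'')$ and $\eta=0$, up to $\Ot(\la)$. Put
\[
\mathsf A(l)=\int_\R\big|\Hd\big[(1-(a+\cdot)^2)|_{[0,l]}\big]\big|\ud a.
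\]
By scaling, the integral of $|\Hd[v\mapsto\ka(\xi_v)]|$ over $s_1$ near $2^{-j}$ is $a_j^2\la^9\mathsf A(l|\om_1|/\la)$. Lemmas \ref{adjoint} and \ref{geometry}, together with \eqref{measure}, now give
\begin{equation}\label{anomaly}
\begin{gathered}
I_{g_j}(\la_jt)=\pi_j(t)-C_ja_j^2\la_j^7t^{-2}\mathsf Q(t)+\Ot(\la_j^{15/2}),\\
\mathsf Q(t)=\int_{\Sp^{d-2}}\int_0^\infty e^{-l/(t|\om_1|)}\mathsf A(l)\frac{\mathrm dl}l\ud\om,
\end{gathered}
\end{equation}
where $\pi_j\in\Pm_M$ and $C_j$ tends to a positive limit.

If $Z''=1-v^2$ and $Z$ has a nonpositive interior minimum at $p$, then $|p|\leq1$ and $Z(v)<0$ for $|v|\geq C$. So only intervals $[a,a+l]\subset[-C,C]$ contribute to $\mathsf A$. Thus $\mathsf A$ has bounded support, is $O(l^4)$, and is positive for small $l$. Hence $\mathsf Q$ is positive and bounded on $(0,\infty)$, and $\mathsf Q(t)\to0$ as $t\to0$.

Let $\mathsf DI(t)=I(t/2)$. We claim that
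\begin{equation}\label{no recurrence}
p(\mathsf D)(t^{-2}\mathsf Q)\not\equiv0\qquad\text{for every nonzero polynomial }p.
\end{equation}
Otherwise $\mathsf Q(2^{-n})$, $n\in\mathbb Z$, would be a bounded two-sided solution of a linear recurrence with constant coefficients. It would then be a finite combination of sequences $e^{\mathrm in\alpha}$ with real $\alpha$. Since it tends to zero as $n\to\infty$, it would vanish, which is false.

\step{3}{Category argument} Let $\mathcal F_n$ be the set of $g\in C^\infty(\Sigma\times\Sp^{d-1})$ for which there is a monic polynomial $p$ of degree $n$, with coefficients bounded by $n$, such that
\[
|p(\mathsf D)I_g(\e)|\leq n\e^{7+1/n}\qquad\text{for }0<\e\leq1.
\]
The polynomials range over a compact set, so $\mathcal F_n$ is closed. Since $(\mathsf D-2^{-a})^{i+1}$ annihilates $\e^a\ln^i\e$, every $g$ with an expansion as in the theorem lies in some $\mathcal F_n$. It suffices to show that $\mathcal F_n$ has no interior point.

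Suppose $g_*$ is one, with polynomial $p_*$. Since $\la_j^{1/(2n)}g_j\to0$ in $C^\infty$, for large $j$ the function $g_*+\la_j^{1/(2n)}g_j$ lies in $\mathcal F_n$, with some polynomial $p_j$. By linearity,
\[
(p_jp_*)(\mathsf D)I_{g_j}(\la_jt)=O\big(\la_j^{7+1/(2n)}\big).
\]
Let $\tilde p$ be a monic polynomial such that $\tilde p(\mathsf D)$ annihilates $\Pm_M$. Apply $(\tilde pp_jp_*)(\mathsf D)$ to \eqref{anomaly} and divide by $a_j^2\la_j^7$. Along a subsequence, $p_j$ tends to a monic $p_\infty$. In the limit we get $(\tilde pp_\infty p_*)(\mathsf D)(t^{-2}\mathsf Q)\equiv0$, contrary to \eqref{no recurrence}. So $\bigcup_n\mathcal F_n$ is meagre, and by Baire's theorem its complement is dense.
\end{proof}

\end{document}
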